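# A proof of Ruzsa's conjecture on congruence-preserving sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruzsa conjectured in 1971 that an integer sequence with $a_{n+k}\equiv a_n \pmod k$ for all $n,k$ and $\limsup |a_n|^{1/n}<e$ is a polynomial. We prove this, using only prime moduli and the weaker growth condition $|a_n|\le \operatorname{lcm}(1,\dots,n)\,e^{-12\sqrt{n\log n}}$. The method also proves a conjecture of van der Poorten: the degree over $\mathbb F_p(x)$ of the reduction of a transcendental diagonal is unbounded. In fact it tends to infinity with $p$.

## 1. Introduction

An integer sequence $(a_n)_{n\ge0}$ is a *pseudo-polynomial* if $a_{n+k}\equiv a_n\pmod k$ for all $n\ge0$ and $k\ge1$. It is a *primary pseudo-polynomial* if this holds whenever $k$ is prime. We call the sequence a *polynomial* if $a_n=P(n)$ for some $P\in\mathbb Q[X]$.

Put $\ell_n=\operatorname{lcm}(1,\dots,n)$. The prime number theorem gives $\ell_n=e^{n+o(n)}$.

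**Conjecture (Ruzsa [Ru]).** A pseudo-polynomial with $\limsup|a_n|^{1/n}<e$ is a polynomial.

### Previous results

The conjecture was known with $e$ replaced by the following constants.

| Constant | Authors |
|---|---|
| $e-1\approx1.718$ | Hall [Ha] and Ruzsa [Ru], 1971 |
| $e^{0.66}\approx1.935$ | Perelli and Zannier [PZ], 1984 |
| $e^{0.75}\approx2.117$ | Zannier [Za], 1996 |

Perelli and Zannier also showed that, under Ruzsa's growth condition, $\sum a_nx^n$ is *D-finite*. This means that it satisfies a nonzero linear differential equation over $\mathbb Q(x)$. Zannier settled the case where this series is algebraic. Delaygue [De] proved the conjecture when the series has at most two singular directions.

### New results

**Theorem 1.** Let $(a_n)$ be a primary pseudo-polynomial such that
$$|a_n|\le \ell_n\exp\big(-12\sqrt{n\log n}\big)\quad\text{for all large } n .$$
Then $(a_n)$ is a polynomial. In particular, Ruzsa's conjecture is true.

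The bound cannot be replaced by $\ell_n$. By Hall's characterization [Ha], the congruences prescribe $a_n$ only modulo $\ell_n$ once the earlier terms are chosen. So uncountably many pseudo-polynomials satisfy $|a_n|\le\ell_n$.

**Theorem 2.** A primary pseudo-polynomial whose generating series is D-finite and has positive radius of convergence is a polynomial.

This answers a question of Delaygue and Rivoal [DR] and implies their Conjecture 3. Convergence is needed, as $a_n=\sum_k\binom nk k!$ shows.

The *diagonal* of $\sum c_{n_1,\dots,n_k}x_1^{n_1}\cdots x_k^{n_k}$ is $\sum c_{n,\dots,n}x^n$. Let $f$ be the diagonal of a rational power series over $\mathbb Q$. Furstenberg [Fu] showed that $f\bmod p$ is algebraic over $\mathbb F_p(x)$ for all large $p$. Upper bounds for its degree are given in [AB, ABC].

Van der Poorten [vdP] conjectured that these degrees are unbounded when $f$ is transcendental. To my knowledge this was known only for special families; see [AB, CFV] for examples. Even the case where the reductions are rational is recorded as open in [DR].

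**Theorem 3.** Let $f$ be the diagonal of a rational power series over $\mathbb Q$, and let $d\ge1$. If $f\bmod p$ has degree at most $d$ over $\mathbb F_p(x)$ for infinitely many primes $p$, then $f$ is algebraic of degree at most $d$ over $\mathbb Q(x)$.

### Method

We cast the D-finiteness step in the form of the scheme that van Gent [vG] uses to prove that short algebraic integers have finitely many decompositions. One considers the convex body of auxiliary polynomials dominated *everywhere* by a weight, estimates its volume, and finds an integral point by Minkowski's theorem. The weight is chosen so that integrality then forces vanishing.

In Section 2 we apply this scheme to recurrence operators, with the product of the primes up to $n$ as the weight. This extends the D-finiteness theorem of [PZ], proved there by a related pigeonhole argument, to the range of Theorem 1.

Passing from D-finite to polynomial needs a second auxiliary construction, which is the main new ingredient. We show that certain lattices of divided derivatives stop growing for infinitely many primes. At such a prime, an auxiliary product of binomial coefficients and Cramer's rule bound the poles of the reduced series independently of the prime.

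The use of the arithmetic of differential equations in this problem goes back to [Za]. Our lattices were suggested by the Frobenius antecedents of Christol and Dwork (see [Ke]), although that theory is not needed for Theorems 1 and 2.

## 2. A recurrence from Minkowski's theorem

Put $\varpi_n=\prod_{p\le n}p$ and $\omega(n)=\sqrt{n\log n}$, with $\omega(0)=0$.

**Lemma 4.** A primary pseudo-polynomial $R$ with $|R(n)|<\varpi_n$ for all $n\ge0$ is zero.

*Proof.* Suppose that $R$ vanishes below $n$. Then $R(n)\equiv R(n-p)=0\pmod p$ for every prime $p\le n$. So $\varpi_n\mid R(n)$, and hence $R(n)=0$. ∎

**Proposition 5.** Under the hypotheses of Theorem 1, the series $\sum a_nx^n$ is D-finite and has positive radius of convergence.

*Proof.* Convergence is clear. Since $\log(\ell_n/\varpi_n)=O(\sqrt n)$, there is $A\ge1$ such that
$$|a_n|\le A\varpi_ne^{-11.5\,\omega(n)}\qquad(n\ge0).$$
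Let $N$ be a large integer and put
$$w=\omega(N),\qquad I=\lceil 4w/\log N\rceil,\qquad J=\lceil w\rceil,\qquad H=e^{3w}.$$
Then $IJ\ge4N$ and $\sqrt N\le J\le N$. For $c\in\mathbb R^{IJ}$ define
$$R_c(n)=\sum_{0\le i<I}\ \sum_{0\le j<J}c_{ij}\,n^ia_{n+j}.$$
Consider the symmetric convex set
$$\mathcal K=\{c\in[-2H,2H]^{IJ}:\ |R_c(n)|<\varpi_n\text{ for all }n\ge0\}.$$

The Brun–Titchmarsh inequality [MV, Theorem 2] states that $\pi(n+J)-\pi(n)\le2J/\log J$. With $n_*=\max(n,N)$, it gives
$$\log(\varpi_{n+J}/\varpi_n)\le 4J\,\frac{\log(2n_*)}{\log N}.$$
So, if $N$ is large enough, then for all $c\in[-2H,2H]^{IJ}$ and all $n\ge0$,
$$
\begin{aligned}
\log\frac{|R_c(n)|}{\varpi_n}
&\le\log(2AHIJ)+I\log n_*+4J\frac{\log(2n_*)}{\log N}-11.5\,\omega(n)\\
&\le 11.25\,w\,\frac{\log n_*}{\log N}-11.5\,\omega(n).
\end{aligned}\tag{1}
$$
For $n\ge N$ we have $w\log n/\log N\le\omega(n)$, so the right side of (1) is negative. Thus the conditions with $n\ge N$ in the definition of $\mathcal K$ hold automatically. For $n<N$, (1) gives $|R_c(n)|\le e^{11.25w}\varpi_n$.

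Partition the cube $[-H,H]^{IJ}$ according to the vector $(\lfloor R_c(n)/\varpi_n\rfloor)_{0\le n<N}$. There are at most $(2e^{11.25w}+2)^N\le e^{11.5wN}$ classes. The difference of two points in the same class lies in $\mathcal K$, so $\mathcal K$ contains a translate of each class. Therefore
$$\operatorname{vol}\mathcal K\ge(2H)^{IJ}e^{-11.5wN}\ge2^{IJ}e^{12wN-11.5wN}>2^{IJ}.$$

By Minkowski's theorem, $\mathcal K$ contains a nonzero $c\in\mathbb Z^{IJ}$. The sequence $R_c$ is a primary pseudo-polynomial, so it vanishes by Lemma 4. This is a nontrivial linear recurrence for $(a_n)$ with polynomial coefficients, which is equivalent to D-finiteness. ∎

Theorem 1 therefore follows from Theorem 2.

## 3. Lattices of divided derivatives

In Sections 3 and 4, $f\in\mathbb Q[[x]]$ is a nonzero D-finite series with positive radius of convergence. We assume that $uf(vx)\in\mathbb Z[[x]]$ for some positive integers $u,v$. Such a series is a G-function in Siegel's sense.

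Write $\partial=d/dx$. Let
$$L=\sum_{i=0}^rA_i(x)\partial^i,\qquad A_i\in\mathbb Z[x],$$
be a nonzero operator of minimal order $r\ge1$ annihilating $f$. Then $f,f',\dots,f^{(r-1)}$ are linearly independent over $\mathbb Q(x)$, and hence over $\overline{\mathbb Q}(x)$. Write
$$f^{[j]}:=\frac{f^{(j)}}{j!}=\sum_{i<r}G_{j,i}\,f^{(i)},\qquad G_{j,i}\in\mathbb Q(x).$$

Let $v_p$ be the Gauss valuation on $\mathbb Q(x)$. On a polynomial it is the least $p$-adic valuation of a coefficient. Let $h_p(n)$ be the least integer $h\ge0$ with $v_p(G_{j,i})\ge-h$ for all $j\le n$ and $i<r$.

We use two classical theorems about the minimal operator of a G-function.

**(C) Chudnovsky's theorem** ([CC]; [DGS, Ch. VIII]). The operator $L$ satisfies Galochkin's condition: there is a constant $C$ with
$$\sum_ph_p(n)\log p\le Cn\qquad(n\ge1).$$

**(K) The André–Chudnovsky–Katz theorem** ([An]; [DGS, Theorem III.6.1 and Chs. VII–VIII]). Every point of $\mathbb P^1(\overline{\mathbb Q})$ is an ordinary or regular singular point of $L$, and all local exponents are rational.

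Put
$$D=r+\max_i\deg A_i,\qquad B=rD.$$
For a prime $p\ge r$, let $\mathcal O\subset\mathbb Q(x)$ be the valuation ring of $v_p$. It is a discrete valuation ring with uniformizer $p$. It is stable under every $\partial^j/j!$, because $\varphi(x+\varepsilon)\in\mathcal O[[\varepsilon]]$ for $\varphi\in\mathcal O$.

For real $y>0$ define
$$\Lambda(y)=\sum_{0\le j<y}\mathcal O f^{[j]}.$$
The module $\Lambda(r)$ is free of rank $r$. For integers $n\ge r$ we have $\Lambda(r)\subseteq\Lambda(n)\subseteq p^{-h_p(n)}\Lambda(r)$. Hence
$$\operatorname{length}\big(\Lambda(n)/\Lambda(r)\big)\le r\,h_p(n).\tag{2}$$

Call a positive integer $n$ **flat at $p$** if $\Lambda(n/B)=\Lambda(rn+1)$.

**Lemma 6.** There is an integer $\kappa\ge1$ such that $\kappa p$ is flat at $p$ for infinitely many primes $p$.

*Proof.* Choose $K$ with $\sum_{k=2}^K1/k>rC$. Suppose that
$$\Lambda(p)\subsetneq\Lambda(2p)\subsetneq\dots\subsetneq\Lambda(Kp)$$
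for all primes $p\ge p_0$, where $p_0\ge r$. For these primes, (2) gives
$$rh_p(n)\ge\#\{k:2\le k\le K,\ kp\le n\}.$$
By (C) and the prime number theorem,
$$rCn\ge\sum_{k=2}^K\ \sum_{p_0\le p\le n/k}\log p=\Big(\sum_{k=2}^K\frac1k+o(1)\Big)n\qquad(n\to\infty).$$
This is a contradiction. So for infinitely many $p>K$ there is $k$ with $1\le k<K$ and $\Lambda(kp)=\Lambda((k+1)p)$.

Fix such $p$ and $k$. We show by induction that $f^{[j]}\in\Lambda(kp)$ for all $j<p^2$. This holds for $j<(k+1)p$. For larger $j<p^2$, the induction hypothesis gives
$$f^{[j-p]}=\sum_{i<kp}\varphi_if^{[i]},\qquad\varphi_i\in\mathcal O.$$
Applying $\partial^p/p!$ and Leibniz's rule, we get
$$\binom jp f^{[j]}\in\Lambda((k+1)p)=\Lambda(kp).$$
Since $\binom jp\equiv\lfloor j/p\rfloor\not\equiv0\pmod p$, the induction is complete.

Thus $\Lambda(Kp)=\Lambda(p^2)$. With $\kappa=BK$, the integer $\kappa p$ is flat at $p$ as soon as $r\kappa p+1\le p^2$. ∎

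## 4. The auxiliary identity

Theorems 1 and 2 use only the point $\xi=\infty$ below. The other points are needed for Theorem 3.

For $\xi\in\mathbb P^1(\overline{\mathbb Q})$, put $t=x-\xi$, or $t=1/x$ if $\xi=\infty$. Let $\theta=t\,d/dt$. By (K) and Fuchs's criterion, the equation $Lf=0$ can be written as
$$\sum_{i=0}^rq_i(t)\,\theta^if=0,\qquad q_i\in\overline{\mathbb Q}[t],\quad\deg q_i\le D,\quad q_r(0)=1.\tag{3}$$
To obtain this form, expand $t^rL$ in powers of $\theta$ (or $t^Dx^rL$ if $\xi=\infty$), remove the common power of $t$, and scale by a constant. Put $q=q_r$. The indicial polynomial is
$$\chi(T)=\sum_iq_i(0)T^i=\prod_{i=1}^r(T-\rho_i),\qquad\rho_i\in\mathbb Q.$$

Let $S$ consist of $\infty$ and the zeros of $A_r$. For $\xi\notin S$ we have $q=A_r(\xi+t)/A_r(\xi)$, and the exponents $\rho_i$ are $0,\dots,r-1$. So there are positive integers $m,M$ such that, at every point $\xi$,
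$$\rho_i\in\tfrac1m\mathbb Z\cap[-M,M].$$

For each prime $p$, fix an extension of the $p$-adic valuation to $\overline{\mathbb Q}$. From now on, *integral* means of nonnegative valuation, and a bar denotes reduction. Call $\xi$ **admissible** if it is integral or $\infty$, and $q$ has integral coefficients. For large $p$, all points of $S$ are admissible.

Our auxiliary polynomial is
$$P_n(T)=\prod_{i=1}^r\binom{T-\rho_i}{n}=\frac1{n!^{\,r}}\prod_{j=0}^{n-1}\chi(T-j).$$
If $p\nmid m$, it maps $\mathbb Z_{(p)}$ into $\mathbb Z_{(p)}$. It is then a $\mathbb Z_{(p)}$-linear combination of the $\binom Tj$ with $j\le rn$.

**Proposition 7.** Let $p\ge r$ be a prime not dividing $m$. Let $\xi$ be admissible and let $n$ be flat at $p$. Then there are integers $j_1,\dots,j_r\ge0$ and polynomials $\Delta,U_1,\dots,U_r\in\overline{\mathbb Q}[t]$ with integral coefficients such that
$$\Delta(t)\,P_n(\theta)f=t^n\sum_{i=1}^rU_i(t)\binom{\theta}{j_i}f,\tag{4}$$
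where $\overline\Delta\ne0$ and $\operatorname{ord}_{t=0}\overline\Delta<n$.

*Proof.* Let $V\subset\overline{\mathbb Q}((x))$ be the $\overline{\mathbb Q}(t)$-span of the derivatives of $f$. *Coordinates* refer to its basis $f,\theta f,\dots,\theta^{r-1}f$.

*Step 1: degrees.* We claim that, for $P\in\mathbb Q[T]$ of degree at most $j$, the coordinates of $q^jP(\theta)f$ are polynomials in $t$ of degree at most $jD$.

Let $\mathsf A$ be the companion matrix of (3). The entries of $q\mathsf A$ are polynomials of degree at most $D$. The coordinate row $Y_j$ of $q^j\theta^jf$ satisfies
$$Y_{j+1}=q\,\theta Y_j-j(\theta q)Y_j+Y_j\,q\mathsf A.$$
The claim follows by induction and linearity.

*Step 2: vanishing at $t=0$.* Let $\mathcal M\subset V$ consist of the elements whose coordinates are regular at $t=0$. Since $q(0)=1$, the operator $\theta$ preserves $\mathcal M$. It acts on $\mathcal M/t\mathcal M$ with characteristic polynomial $\chi$.

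As $\theta t^j=t^j(\theta+j)$, the Cayley–Hamilton theorem gives
$$\chi(\theta-j)\,t^j\mathcal M\subseteq t^{j+1}\mathcal M.$$
Hence $P_n(\theta)f\in t^n\mathcal M$. Together with Step 1, this shows that the coordinates of
$$W=q^{rn}P_n(\theta)f$$
are polynomials divisible by $t^n$.

*Step 3: a basis of small degree.* The Gauss valuations of $\overline{\mathbb Q}(x)$ with respect to $x$ and to $t$ agree, because $\xi$ is integral or $\infty$. Let $\widetilde{\mathcal O}$ be their valuation ring. Both $t$ and $q$ are units in it.

The module $\widetilde{\mathcal O}\Lambda(y)$ is generated by the elements $\binom\theta jf$ with $j<y$. For finite $\xi$, this follows from $\binom\theta jf=t^jf^{[j]}$. For $\xi=\infty$ we have $x^jf^{[j]}=\binom{-\theta}jf$, and both $\{\binom{-T}j\}_{j<y}$ and $\{\binom Tj\}_{j<y}$ are $\mathbb Z$-bases of the integer-valued polynomials of degree less than $y$.

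By flatness,
$$W\in\widetilde{\mathcal O}\Lambda(rn+1)=\widetilde{\mathcal O}\Lambda(n/B),$$
and this module spans $V$. It is generated by the elements $q^j\binom\theta jf$ with $j<n/B$. Choose $r$ of them,
$$w_i=q^{j_i}\binom\theta{j_i}f\qquad(1\le i\le r),$$
whose coordinate determinant $\Delta_0$ is nonzero and has the least possible valuation. By Cramer's rule they form an $\widetilde{\mathcal O}$-basis of the module. By Step 1, $\Delta_0$ is a polynomial with
$$\deg\Delta_0\le D\sum_ij_i<rD\cdot\frac nB=n.$$

*Step 4: Cramer's rule.* Write $W=\sum_i\gamma_iw_i$ with $\gamma_i\in\widetilde{\mathcal O}$. By Cramer's rule and Step 2,
$$\Delta_0\gamma_i\in t^n\overline{\mathbb Q}[t].$$
Multiply $\Delta_0$ by a constant so that its Gauss valuation is $0$. Then each $t^{-n}\Delta_0\gamma_i$ is a polynomial lying in $\widetilde{\mathcal O}$, so its coefficients are integral. Put
$$\Delta=q^{rn}\Delta_0,\qquad U_i=q^{j_i}t^{-n}\Delta_0\gamma_i.$$
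Then (4) holds. Since $\bar q(0)=1$, we have $\overline\Delta\neq0$ and $\operatorname{ord}_{t=0}\overline\Delta\le\deg\Delta_0<n$. ∎

To use (4), we need $P_n$ to be a unit at points to the left of all the exponents.

**Lemma 8.** Let $\nu,m',\kappa,s$ be positive integers with $p\nmid m'$, and put $n=\kappa p^s$. If $\nu+m'n\le p^{s+1}$, then $\binom{-\nu/m'}{n}$ is a $p$-adic unit.

*Proof.* Up to a unit, this number is
$$\frac{\prod_{j=0}^{n-1}(\nu+m'j)}{\prod_{j=0}^{n-1}(1+j)}.$$
For $1\le l\le s$, each product has exactly $n/p^l$ factors divisible by $p^l$. All factors lie strictly between $0$ and $p^{s+1}$. So the two products have the same valuation. ∎

## 5. Proof of Theorems 1 and 2

Let $(a_n)$ be as in Theorem 2 and put $F=\sum a_nx^n$. Define
$$f(x)=\frac1{1+x}F\Big(\frac x{1+x}\Big)=\sum_{k\ge0}b_kx^k\in\mathbb Z[[x]].$$
Then $a_n=\sum_kb_k\binom nk$, so it suffices to show that $f$ is a polynomial. We may assume $f\ne0$. The series $f$ is D-finite and has positive radius of convergence, so Sections 3 and 4 apply to it.

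For each prime $p$, periodicity gives $\overline F=Q(x)/(1-x)^p$, where $Q\in\mathbb F_p[x]$ has degree less than $p$. Hence
$$\bar f=(1+x)^{p-1}Q\Big(\frac x{1+x}\Big)$$
is a polynomial of degree less than $p$.

Take $\xi=\infty$, so that $t=1/x$ and $\theta x^k=-kx^k$. By Lemma 6 there are a fixed $\kappa$ and infinitely many primes $p$ at which $n=\kappa p$ is flat. After discarding finitely many of them, Proposition 7 applies and
$$m(p+M)+m\kappa p\le p^2.\tag{5}$$

We claim that $\deg\bar f\le M$ for each remaining prime. Suppose instead that $\delta=\deg\bar f$ satisfies $M<\delta<p$. Then
$$-\delta-\rho_i=-\nu_i/m$$
with integers $0<\nu_i\le m(p+M)$. By (5) and Lemma 8 with $s=1$, the number $P_n(-\delta)$ is a $p$-adic unit.

Now
$$P_n(\theta)f=\sum_kP_n(-k)\,b_k\,t^{-k},\qquad\binom\theta jf=\sum_k\binom{-k}j b_k\,t^{-k},$$
and all the multipliers of the $b_k$ are $p$-integral. So the reductions of these series are Laurent polynomials in $t$. The first has order exactly $-\delta$ at $t=0$, and the others have order at least $-\delta$.

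Reduce (4). We obtain an equality of Laurent polynomials in $t$. Its left side has order less than $n-\delta$, and its right side has order at least $n-\delta$. This contradiction proves the claim.

Thus each $b_k$ with $k>M$ is divisible by infinitely many primes, and so is zero. This proves Theorem 2. With Proposition 5, it proves Theorem 1. ∎

## 6. Proof of Theorem 3

Let $f\ne0$ be the diagonal of a rational power series over $\mathbb Q$. It satisfies the standing hypotheses of Section 3 [Ch]. We need one more known fact.

**(D)** For every sufficiently large prime $p$,
$$h_p(n)\le(r-1)\frac{\log n}{\log p}+O_p(1).$$

Indeed, $f$ satisfies a Picard–Fuchs equation [Ch]. For almost all $p$, such an equation has a Frobenius structure, so its solutions at the generic point converge in the open disc of radius $1$ ([An, Ch. V]; [Ke, Theorem 22.2.1]; see also [VM, §2]). The right factor $L$ inherits this convergence. The Dwork–Robba theorem [DGS, Theorem IV.3.1] then bounds the Gauss norms of the $G_{j,i}$ by $O_p(j^{r-1})$, which is (D).

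**Lemma 9.** There is an integer $\kappa_0$ with the following property. For every large prime $p$, there are infinitely many $s$ such that $\kappa p^s$ is flat at $p$ for some integer $1\le\kappa\le\kappa_0$.

*Proof.* Put $\lambda=2rB$ and $\kappa_0=\lambda^{r^2}$. Let $p\ge2r\kappa_0$ satisfy (D). For $s\ge1$ and $1\le i\le r^2$, put $n_i=\lambda^ip^s$. The intervals $[n_i/B,\ rn_i+1]$ lie in $[p^s,p^{s+1}]$ and have disjoint interiors. If no $n_i$ is flat, it follows that
$$\operatorname{length}\big(\Lambda(p^{s+1})/\Lambda(p^s)\big)\ge r^2.$$
This cannot hold for all large $s$, because (2) and (D) bound the length of $\Lambda(p^s)/\Lambda(r)$ by $r(r-1)s+O_p(1)$. ∎

Put $m'=m\cdot d!$. Fix a large prime $p>2m'\kappa_0$ for which $\bar f$ has degree at most $d$. Write $\mathbb F=\overline{\mathbb F}_p$ and $E=\mathbb F(x,\bar f)\subset\mathbb F((x))$. Let $\Phi$ be the monic minimal polynomial of $\bar f$ over $\mathbb F(x)$.

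Let $\xi$ be admissible, and write $t$ also for the reduction of its local parameter. Since $d<p$, the polynomial $\Phi$ is separable and, by Puiseux's theorem, splits in $\Omega=\mathbb F((t^{1/d!}))$. Its roots are the elements $\sigma\bar f$, where $\sigma:E\to\Omega$ runs over the $\mathbb F(x)$-embeddings.

**Lemma 10.** Write $\sigma\bar f=\sum_\eta c_\eta t^\eta$. If $P\in\mathbb Q[T]$ maps $\mathbb Z$ into $\mathbb Z_{(p)}$, then $\overline{P(\theta)f}\in E$ and
$$\sigma\big(\overline{P(\theta)f}\big)=\sum_\eta\overline{P(\eta)}\,c_\eta t^\eta.$$

*Proof.* It suffices to treat $P=\binom Tj$. Let $z$ be an indeterminate. Put $\varepsilon=tz$ if $\xi$ is finite, and $\varepsilon=-xz/(1+z)$ if $\xi=\infty$.

Taylor expansion with Hasse derivatives, $h(x)\mapsto h(x+\varepsilon)$, is a ring homomorphism
$$\tau:\mathbb F((x))\to\mathbb F((x))[[z]],\qquad\tau(t)=t(1+z).$$
In characteristic zero, the same substitution sends $f$ to $\sum_jz^j\binom\theta jf$. So the coefficient of $z^j$ in $\tau(\bar f)$ is the reduction of $\binom\theta jf$.

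The substitution $t^\eta\mapsto t^\eta(1+z)^\eta$ defines a ring homomorphism $\tau':\Omega\to\Omega[[z]]$. It agrees with $\tau$ on $\mathbb F(t)$.

Apply $\tau$ to the coefficients of $\Phi$ to obtain $\Phi^\tau$. By separability and Hensel's lemma, $\Phi^\tau$ has a root in $E[[z]]$ with constant term $\bar f$. Such a root is unique even in $\mathbb F((x))[[z]]$, so it equals $\tau(\bar f)$.

Both $\sigma(\tau\bar f)$ and $\tau'(\sigma\bar f)$ are roots of $\Phi^\tau$ in $\Omega[[z]]$ with constant term $\sigma\bar f$. They are therefore equal. Comparing coefficients of $z^j$ proves the lemma. ∎

We claim that every root $\sigma\bar f$ has order at least $\min_i\rho_i$ at $t=0$. Suppose that its order $\mu$ is smaller. Then $\mu-\rho_i=-\nu_i/m'$ with positive integers $\nu_i$.

By Lemma 9, choose a flat $n=\kappa p^s$ with $\kappa\le\kappa_0$ and with $s$ so large that every $\nu_i\le p^{s+1}/2$. We also have $m'n\le p^{s+1}/2$. So $P_n(\mu)$ is a $p$-adic unit by Lemma 8.

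Reduce (4) and apply $\sigma$. By Lemma 10, the left side has order less than $n+\mu$, and the right side has order at least $n+\mu$. This contradiction proves the claim.

For large $p$, every point of $\mathbb P^1(\mathbb F)$ has an admissible lift. Points of the reduction $\overline S$ lift to $S$. For any other point, an integral lift $\xi$ has $A_r(\xi)$ a unit. Such a lift is admissible and has exponents $0,\dots,r-1$.

By the claim, the coefficients of $\Phi$ therefore have no poles outside $\overline S$, and have poles of order at most $dM$ on $\overline S$. Clearing denominators shows that the reductions of the series
$$x^if^j\qquad(0\le i\le dM|S|,\quad 0\le j\le d)$$
are linearly dependent over $\mathbb F$.

This finite family does not depend on $p$. If it were linearly independent over $\mathbb Q$, some maximal minor of its coefficient matrix would be a nonzero rational number. That minor would remain nonzero modulo all large primes. Since we have dependence modulo infinitely many primes, the family is dependent over $\mathbb Q$. Hence $f$ is algebraic of degree at most $d$. ∎
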